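# Classification and finiteness of pseudo-Anosov flows on graph manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barbot and Fenley showed that a totally periodic pseudo-Anosov flow on a graph manifold is determined by finite combinatorial data. We prove this for every pseudo-Anosov flow on a graph manifold, transitive or not. We deduce that each graph manifold carries only finitely many pseudo-Anosov flows up to orbit equivalence. For a general graph manifold, this was previously known only for transitive flows and only after lifting to a finite cover.

## 1. Introduction

Pseudo-Anosov flows are understood as in [BF15, BF21]. Anosov flows are included, one-prong orbits are excluded, and transitivity is not assumed. Orbit equivalences preserve the direction of orbits. An *isotopic equivalence* is an orbit equivalence isotopic to the identity.

A *graph manifold* is a closed connected 3-manifold, orientable or not, finitely covered by an irreducible manifold all of whose JSJ pieces are Seifert fibred. We exclude virtually Seifert and Sol manifolds, whose flows are classified in [BF13, Theorems A and B].

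Call a graph manifold *simple* if:

- it is orientable;
- every piece is $\Sigma\times S^1$, with $\Sigma$ orientable and $\chi(\Sigma)<0$;
- no JSJ torus has the same piece on both sides.

Every graph manifold has a finite regular simple cover. Take the cover of [KL, Lemma 2.1], then a cover with bipartite JSJ graph, then the normal core.

### Previous results

Barbot and Fenley [BF15] classified the *totally periodic* flows, those for which the fibre of every piece is homotopic, up to powers, to a closed orbit. In [BF21] they described the flow in a single non-periodic piece, and named finiteness on graph manifolds as the next goal. Tsang [Ts] showed that every pseudo-Anosov flow on a graph manifold is almost equivalent to a totally periodic flow or a suspension, in general on a different manifold.

The strongest previous results are due to Barthelmé and Paulet [BP].

- Two **transitive** flows on an orientable manifold, with equivalent JSJ pieces and the same finite gluing invariant, are orbit equivalent. The proof uses the free homotopy invariant of [BFM]. Without transitivity it gives only equivalence of free homotopy data.
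- The **transitive** flows on a graph manifold fall into finitely many classes **after lifting to a finite cover**. The cover is unnecessary under extra hypotheses on the manifold and the flows.

They ask whether finiteness descends from finite covers. On hyperbolic manifolds, finiteness was proved by Gabai and Li [GL]; see also [BC, BTZ].

### New results

In §3 we attach a *blueprint* to each pseudo-Anosov flow on a simple graph manifold. It consists of fat graphs, standard blocks of two kinds specified by finitely many integers, and a combinatorial matching along the JSJ tori.

**Theorem A (classification).** *Two pseudo-Anosov flows on a simple graph manifold are isotopically equivalent if and only if their blueprints are isomorphic.*

*More generally, let $M$ be any graph manifold and fix a finite regular simple cover. Two pseudo-Anosov flows on $M$ are orbit equivalent by a homeomorphism homotopic to the identity if and only if the blueprints of their lifts admit an isomorphism that is $\pi_1M$-equivariant on lozenges.*

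**Theorem B (finiteness).** *Every graph manifold carries only finitely many pseudo-Anosov flows up to orbit equivalence.*

Theorem A removes total periodicity from the classification in [BF15]. On graph manifolds it gives uniqueness of gluings without the transitivity assumed in [BP]. Theorem B removes both transitivity and the finite cover from the finiteness theorem of [BP] for graph manifolds. It thus proves the finiteness conjecture for these manifolds and answers the descent question for them. We do not determine which abstract blueprints are realised by flows.

The proof of Theorem A develops the itinerary method of [Ba98, BF15, BY]. For Theorem B we bound the blueprints using a symmetric linear system, reminiscent of the equations surveyed in [BS], and then descend using finite subgroups of polycyclic-by-finite groups.

## 2. Background

Unless stated otherwise, $M$ is simple and $G=\pi_1M$.

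### 2.1. The JSJ tree

Let $T$ be the Bass–Serre tree of the JSJ decomposition. Vertex groups are $G_v=F_v\times\langle h_v\rangle$, where $F_v=\pi_1\Sigma_v$ and $h_v$ is the fibre. Edge groups are $G_e\cong\mathbb Z^2$.

If $e=vw$, then $h_v,h_w$ are linearly independent in $G_e$. Distinct edges at $v$ satisfy $G_e\cap G_{e'}=\langle h_v\rangle$. Hence:

**(T)** If $g\neq1$ fixes two distinct edges, then they share a vertex $v$, and $g\in\langle h_v\rangle$.

The group $G$ has trivial centre, each $G_e$ is its own centraliser, and $G_v$ is the centraliser of $h_v$. By [Wa], $\mathrm{Out}(G)$ is the mapping class group of $M$.

Orient $M$ and each $\Sigma_v$, and choose $h_v$ so that $\Sigma_v\times S^1$ has the orientation of $M$. Let $\partial_{v,e}\in G_e$ be the oriented boundary curve of $\Sigma_v\times\{\mathrm{pt}\}$. Let $\omega_{v,e}$ be the intersection form on $G_e$ given by the boundary orientation from $v$. Then
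$$\omega_{v,e}(\partial_{v,e},h_v)=1,\qquad \omega_{w,e}=-\omega_{v,e}\quad(e=vw).$$

### 2.2. Orbit spaces

We use the following standard facts; see [BF13, BM]. The orbit space $\mathcal O$ of the lifted flow $\varphi$ on $\widetilde M$ is a plane with $G$-invariant stable and unstable foliations. We identify points of $\mathcal O$ with orbits.

**(O1)** Point stabilisers are trivial or infinite cyclic. A leaf contains at most one periodic point. The $G$-orbit of a periodic point is closed and discrete.

**(O2)** Let $x\ne y$ be orbits in one unstable leaf of $\widetilde M$, and let $p\in x$. The distance within the leaf from $\varphi^t(p)$ to $y$ tends to infinity as $t\to+\infty$. Distance may be measured by counting plaques. The symmetric statement holds for stable leaves.

**(O3)** Suppose a homeomorphism between the orbit spaces of two pseudo-Anosov flows on closed 3-manifolds preserves each foliation and is equivariant for an isomorphism $\alpha$ of fundamental groups. Then there is an orbit equivalence inducing $\alpha$ ([Ba95]; see [BM] and [BF15, §5.2]).

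A *lozenge* is an open product region $L=S(L)\times U(L)$ bounded by four half-leaves, called its *sides*, which issue from two *corners*. Here $S(L)$ and $U(L)$ are the intervals of stable and unstable leaves meeting $L$.

If $g\ne1$ fixes $L$ and its corners, there are product coordinates $L=\mathbb R^2$ in which $g(s,u)=(s-1,u+1)$ and the corners are $\pm(\infty,\infty)$. Distinct lozenges fixed in this way by the same $g$ are disjoint.

A *chain* is a bi-infinite sequence of lozenges $L_i$ with corners $a_i,a_{i+1}$, where the $a_i$ are distinct. We regard it as a simplicial line. If $G_e$ preserves a chain, it acts on it by translations with infinite cyclic kernel.

**(O4)** If $G_e$ preserves more than one chain, it preserves exactly two, and the two kernels differ. In each of these chains, consecutive lozenges always share a side [BF13, §5].

A *Birkhoff plane* over a $G_e$-invariant chain is a properly embedded, $G_e$-invariant, cocompact plane $B\subset\widetilde M$ made of the corner orbits and of transverse bands, one projecting homeomorphically onto each lozenge. In $\widetilde M/G_e$, the torus $B/G_e$ is homotopic to the JSJ torus. The two sides of $B$ are therefore at finite Hausdorff distance from the two sides of the JSJ plane. We label them by the endpoints of $e$.

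### 2.3. Two kinds of blocks

A *block* consists of two lines $S,U$ with a group action, an invariant open set $\Omega\subset S\times U$, and two families of rectangles in $\Omega$, called *entrance* and *exit* lozenges, which are arranged in chains. Stable and unstable leaves are the fibres of the projections to $S$ and $U$. An isomorphism of blocks is a pair of equivariant homeomorphisms preserving this structure.

**Scalloped blocks.** The group is $G_e$, and $\Omega=S\times U$. Each line has a closed discrete invariant set of marked points, ordered like $\mathbb Z$. The group translates these sets through independent homomorphisms $\sigma^s,\sigma^u:G_e\to\mathbb Z$. On each line, a generator of the corresponding kernel fixes exactly the marked points, and these are alternately attracting and repelling.

The intervals between consecutive marked points are called *narrow*. The exit lozenges are the sets $J\times U$ and the entrance lozenges are the sets $S\times J$, with $J$ narrow. Each family, in its natural order, is one chain.

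**Geodesic blocks.** The group is $G_v$. Fix a finite-area hyperbolic structure on the interior of $\Sigma_v$. Identify its circle at infinity with $\mathbb R/\mathbb Z$, oriented so that the parabolics $\partial_{v,e}$ move points positively.

Let $\rho$ be a lift to $\mathbb R$ of the action of $G_v$ on this circle, such that $h_v$ translates by an integer $k_v\ne0$. For an edge $e$ at $v$, let $\Pi_e\subset\mathbb R$ be the preimage of the point fixed by $G_e$. The union $\Pi$ of the $\Pi_e$ is dense. The group $G_e$ translates $\Pi_e$ through a homomorphism
$$\tau_{v,e}:G_e\to\mathbb Z,\qquad \tau_{v,e}(h_v)=k_v.$$
The stabiliser of $p\in\Pi_e$ is the cyclic group $\ker\tau_{v,e}$. The relative Euler number formula for a Fuchsian group gives
$$\sum_e\tau_{v,e}(\partial_{v,e})=\chi(\Sigma_v),\tag{1}$$
with one term for each boundary component of $\Sigma_v$.

The lines $S,U$ come with equivariant nondecreasing surjections $c^s,c^u$ onto $(\mathbb R,\rho)$, whose nontrivial fibres lie exactly over $\Pi$. A generator of the stabiliser of $p\in\Pi$ has finitely many fixed points in each fibre over $p$, and each is attracting or repelling. They cut the two fibres into $m^s(p)$ and $m^u(p)$ open *narrow* intervals. Set
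$$\Omega=\{(s,u):c^s(s)<c^u(u)<c^s(s)+1\}.$$
With $J$ ranging over the narrow intervals above $p$:

- the *exit run* of $p$ consists of the lozenges $J\times(c^u)^{-1}(p,p+1)$;
- the *entrance run* of $p$ consists of the lozenges $(c^s)^{-1}(p-1,p)\times J$.

List each run in increasing order. The chain of $e$ is
$$\dots,\ \text{entrance run of }p,\ \text{exit run of }p,\ \text{entrance run of }p+1,\ \dots\qquad(p\in\Pi_e).$$
A junction between two runs is a *turn*. The two lozenges at a turn share no side.

Both kinds of blocks have the following properties, directly from the definitions.

**(B1)** In each line, the narrow intervals are disjoint and have dense union. They are the $S(L)$ with $L$ an exit, and the $U(L)$ with $L$ an entrance. The lozenges have dense union in $\Omega$.

**(B2)** Let $K$ be an entrance and $L$ an exit. Either both $S(K)\cap S(L)$ and $U(K)\cap U(L)$ are empty, or
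$$S(L)\subsetneq S(K)\quad\text{and}\quad U(K)\subsetneq U(L).$$
In the second case we write $K\to L$.

**(B3)** Any pair of homeomorphisms of $S$ and $U$ that are the identity outside the narrow intervals preserves $\Omega$ and each lozenge.

**(B4)** Consecutive exits in a chain share a stable side. Consecutive entrances share an unstable side.

**Lemma 1.** *Up to isomorphism, a scalloped block is determined by $(\sigma^s,\sigma^u)$, and a geodesic block by $(\rho,m^s,m^u)$.*

*Proof.* In the scalloped case, match the marked points in increasing order, attracting with attracting. In the geodesic case, match the one-point fibres over $\mathbb R\setminus\Pi$, and match the fixed points in each remaining fibre in increasing order. The directions of motion on corresponding narrow intervals then agree, because they alternate and $\rho$ determines the direction just outside the fibre.

Choose one narrow interval from each orbit. Its stabiliser is cyclic and acts freely, so there is an increasing conjugacy to the corresponding interval. Extend equivariantly. The resulting increasing bijections of the lines give the isomorphism. ∎

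The lifts $\rho$ form a torsor over $\mathrm{Hom}(G_v,\mathbb Z)$, and $\Pi/G_v$ is finite. So a block is specified by finitely many integers.

### 2.4. The structure theorems of Barbot and Fenley

Fix a flow. A vertex $v$ is *periodic* if a nontrivial power of $h_v$ fixes a point of $\mathcal O$, and *free* otherwise. Subdivide each edge $e$ joining two periodic vertices by a new *scalloped* vertex, with group $G_e$. Call the resulting tree $T'$. Its free and scalloped vertices are called *chambers*. Every edge of $T'$ has at most one periodic endpoint.

**Structure theorem** [BF13, BF15, BF21]**.** *There is a $G$-equivariant family of closed sets $N_v\subset\widetilde M$, indexed by the vertices of $T'$, with the following properties. The components of $\widetilde M\setminus N_v$ correspond to the edges $e$ at $v$. The component $W_{v,e}$ is the side facing away from $v$ of a Birkhoff plane $B_{v,e}\subset N_v$ over a $G_e$-invariant chain $C_{v,e}$. Moreover:*

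1. *If $v$ is periodic, $N_v$ is a union of orbits and bands over a tree $Y_v$ of lozenges fixed by $h_v$. The group $F_v$ acts freely on $Y_v$, and $Y_v/F_v$ is a spine of $\Sigma_v$ without vertices of valence one. The chain $C_{v,e}$ is the axis of $G_e$. Each lozenge of $Y_v$ lies in exactly two of these chains, one for each side of its band.*

2. *If $v$ is a chamber, the set $\Omega_v\subset\mathcal O$ of orbits meeting the interior of $N_v$ is, equivariantly and with its foliations, the set $\Omega$ of a block. The block is geodesic if $v$ is free and scalloped otherwise. Its chains are the $C_{v,e}$. Orbits enter $N_v$ through the entrance lozenges and leave through the exit lozenges.*

*The trees $Y_v$ and the sets $\Omega_v$ depend only on the flow.*

We explain how this formulation corresponds to the sources. Item 1 is [BF13, Theorem F], with $N_v$ the lifted spine. For a scalloped vertex, $N_v$ is the region between two disjoint lifted spines. The orbits meeting its interior are those crossing the lifted transverse torus, and they form a scalloped region [BF15, Propositions 3.2 and 3.4 and their proofs].

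For a free vertex, $N_v$ is the lift of the compact submanifold $\hat P\subset\widetilde M/G_v$ in [BF21, Main Theorem]. That theorem identifies the flow and its foliations on $\hat P$ with a hyperbolic blow-up of a finite cover of a geodesic flow. Our geodesic block is the orbit space description of this model [BF21, §4.3]. Indeed, a geodesic meets the interior of the convex core exactly when its endpoints do not lie in the closure of one gap of the limit set. The maps $c^s,c^u$ collapse the gaps. The blow-up changes the actions only inside the gaps, subdividing the boundary lozenges into runs.

We take the boundary annuli of $\hat P$ to be elementary, so that the boundary contains every corner. If a run is carried by one transverse annulus, push it outwards onto the intermediate corners, reversing [BF15, Lemma 3.3]. This does not change $\Omega_v$.

## 3. The blueprint

For an edge $e=vw$ of $T'$ we have $C_{v,e}=C_{w,e}$. At a scalloped vertex this holds by construction. Otherwise one endpoint is free, its chain has turns, and (O4) applies.

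Write $C_e$ for this chain. Let $\mathcal L$ be the set of lozenges in all the $C_e$, and let $\Delta$ be the set of their corners. Both are finite modulo $G$, so $\Delta$ is closed and discrete.

**Definition.** The *blueprint* of the flow consists of:

- the *local models*: the tree $Y_v$ at each periodic vertex and the block at each chamber;
- the *gluings*: for each edge $e=vw$, the identification of the simplicial lines $C_{v,e}$ and $C_{w,e}$.

An *isomorphism* between two blueprints with the same periodic vertices is a $G$-equivariant family of isomorphisms of local models that commutes with the gluings.

A gluing records only which lozenge is matched with which. It records no map between their points. Two equivariant gluings of the same chains differ by an integer shift. By Lemma 1, a blueprint is therefore a finite combinatorial object.

The planes $B_{v,e}$ and $B_{w,e}$ need not coincide, so the sets $N_v$ need not tile $\widetilde M$. The next three statements show that they fit together in the orbit space.

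**Lemma 2.** *Let $B,B'$ be Birkhoff planes over $C_e$, and let $x\notin\Delta$. If $x$ lies in a lozenge of $C_e$, it crosses $B$ and $B'$ in the same direction. Otherwise it lies on the same side of both.*

*Proof.* Let $L\in C_e$ have corners $a,b$ and stabiliser $\langle g\rangle$ in $G_e$. The preimage of $L\cup\{a,b\}$ in $\widetilde M$ is contractible. Hence the two closed bands over $L$ are homotopic within it, $\langle g\rangle$-equivariantly and relative to their boundary.

Doing this for each $G_e$-orbit of lozenges gives a homotopy from $B/G_e$ to $B'/G_e$. A point outside its track lies on the same side of both tori. An orbit in no lozenge of $C_e$ misses the lifted track. An orbit $x\in L$ meets it in a compact set, because $\langle g\rangle x$ is closed and discrete in $L\cup\{a,b\}$. So each end of $x$ lies on the same side of both planes. ∎

**Lemma 3.** *Each $L\in\mathcal L$ is an exit of exactly one chamber $o(L)$ and an entrance of exactly one chamber $t(L)$. These chambers are either adjacent in $T'$, or separated by a single periodic vertex $u$ with $L\in Y_u$.*

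*Proof.* Suppose $L\in C_e\cap C_{e'}$ with $e\neq e'$. Since corner stabilisers are cyclic, some $g\ne1$ in $G_e\cap G_{e'}$ fixes $L$ and its corners.

The edges $e,e'$ are not the two halves of one edge of $T$, since the kernels of those two chains are generated by independent fibres. By (T), the underlying edges of $T$ share a vertex $u$, and $g\in\langle h_u\rangle$. Thus $u$ is periodic. Independence of the fibres again shows that $e$ and $e'$ are incident to $u$ in $T'$.

There are therefore two cases. Either $L$ lies in exactly two chains, at a periodic vertex and on opposite sides of its band. Or it lies in exactly one chain, whose edge then joins two chambers. In both cases Lemma 2 shows that orbits in $L$ leave one of the two chambers and enter the other. ∎

**Proposition 4.** *The sets $\Omega_r$ cover $\mathcal O\setminus\Delta$. If $x\notin\Delta$ lies in $\Omega_r\cap\Omega_{r'}$, there are chambers $r=r_0,\dots,r_n=r'$ and lozenges $L_i\ni x$ with $\{o(L_i),t(L_i)\}=\{r_{i-1},r_i\}$.*

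*Proof.* Fix $x\notin\Delta$. Call an edge $e$ *crossed* if $x$ lies in a lozenge of $C_e$. Orient every other edge towards the side containing $x$. This is well defined by Lemma 2. Call a vertex $v$ *visited* if $x$ meets $N_v$.

At a visited vertex, every uncrossed edge points inwards. At an unvisited vertex, $x$ lies in a single $W_{v,e}$. Then $e$ points outwards, and all other edges are uncrossed and point inwards.

Suppose no vertex is visited. Following the arrows gives an infinite ray in $T'$ with $x\subset W_{v_i,e_i}$ for all $i$. Each $W_{v_i,e_i}$ lies within a uniform distance of the JSJ half-space beyond $e_i$. These half-spaces leave every compact set, a contradiction.

So some vertex is visited. If it is a chamber $r$, then $x\in\Omega_r$. If it is periodic, then $x$ lies in a lozenge $L\subset\Omega_{o(L)}$.

Now consider the geodesic between two visited vertices, and suppose one of its edges is uncrossed. The tail of that edge is unvisited, so the preceding edge of the geodesic is uncrossed and points the same way. Continuing, we find an outward edge at an endpoint of the geodesic, which is impossible.

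Thus all edges of the geodesic are crossed. At a periodic vertex $u$ on it, the two lozenges containing $x$ coincide, because distinct lozenges of $Y_u$ are disjoint. The chambers along the geodesic form the required sequence. ∎

## 4. Proof of Theorem A

**Lemma 5.** *A nonempty open set $V\subset\mathcal O$ is contained in only finitely many lozenges of $\mathcal L$.*

*Proof.* Otherwise $V\subset g_nL$ for infinitely many distinct translates of one lozenge $L$. Let $A$ be a closed band over $L$, cocompact under its stabiliser. Fix $x\in V$ and a point $p$ on $x$, and define $t_n$ by $\varphi^{t_n}(p)\in g_nA$.

The translates of $A$ are locally finite, so $|t_n|\to\infty$. Passing to a subsequence, assume $t_n\to+\infty$; the other case is symmetric. After changing $g_n$ by the stabiliser of $A$ and passing to a further subsequence,
$$q_n=g_n^{-1}\varphi^{t_n}(p)\longrightarrow q\in A.$$

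The distance from $q_n$ to the flow saturation of the stable sides of $L$, measured in the unstable leaf of $q_n$, is bounded. If $q$ projects into $L$, this holds because its unstable leaf crosses those sides transversely. If $q$ lies on a corner orbit, it follows from the local product structure in a quadrant.

Let $\sigma\subset V$ be a compact unstable segment with $x$ in its interior. Since $g_n^{-1}\sigma\subset L$, a leafwise path from $q_n$ to a stable side crosses one of the two orbits bounding $g_n^{-1}\sigma$. So $\varphi^{t_n}(p)$ stays at bounded leafwise distance from the union of the two orbits bounding $\sigma$. This contradicts (O2). ∎

**Proposition 6.** *Let $L\mapsto L'$ be the bijection of lozenges given by an isomorphism between the blueprints of $\varphi$ and $\varphi'$. There is a unique homeomorphism $H:\mathcal O\to\mathcal O'$ that preserves each foliation and satisfies $H(L)=L'$ for all $L\in\mathcal L$.*

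*Proof.* **Step 1: nested intervals.** For a chamber $r$, let $S_r,U_r$ be the lines of its block. Each $S(L)$ is a narrow interval of $S_{o(L)}$ and also an interval of $S_{t(L)}$. Consider a path
$$L_1\to L_2\to\dots\to L_n,\qquad o(L_1)=r,\quad t(L_i)=o(L_{i+1}).$$
It gives inclusions $S(L_n)\subset\dots\subset S(L_1)\subset S_r$. Call the image of $S(L_n)$ an *interval of level $n$* in $S_r$. By (B1), (B2) and induction, the intervals of each level are disjoint and have dense union.

We claim that the set $D_r$ of endpoints of intervals of all levels is dense. An open interval $I$ missing $D_r$ would lie in an interval of every level. This gives an infinite path $L_1\to L_2\to\cdots$ with $I\subset S(L_n)$ for all $n$. By (B2), the $L_n$ are distinct and all contain $I\times U(L_1)$. This contradicts Lemma 5.

**Step 2: correcting the local maps.** Let $f_r:S_r\to S'_r$ be the maps given by the isomorphism of blueprints. Both $f_{o(L)}$ and $f_{t(L)}$ restrict to homeomorphisms $S(L)\to S(L')$. Both commute with a nontrivial element fixing $L$ and its corners, and this element acts freely on these intervals. So the two maps induce the same bijection of ends.

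Set $f_r^0=f_r$ and
$$f_r^{n+1}=\begin{cases}f^n_{t(L)}&\text{on }S(L),\text{ for each exit }L\text{ of }r,\\ f_r&\text{elsewhere.}\end{cases}$$
Inductively, $f_r^{-1}f_r^n$ is an increasing homeomorphism equal to the identity outside the narrow intervals. Indeed, by (B3) and the induction hypothesis, $f^n_{t(L)}$ maps $S(L)$ onto $S(L')$ with the same bijection of ends as $f_{o(L)}$. Hence $f_r^{n+1}$ is a monotone bijection.

The bijection $L\mapsto L'$ preserves the relation $\to$. Induction on $n$ gives two facts for all $m\ge n-1$:

- $f_r^m$ maps each interval of level $n$ onto the corresponding interval;
- $f_r^m=f_r^{n-1}$ outside the intervals of level $n$.

So the sequence $f_r^m$ is eventually constant at each point of $D_r$, and it defines a monotone bijection $D_r\to D'_r$. By Step 1, applied to both flows, this extends to a homeomorphism $H_r^s:S_r\to S'_r$.

The map $H_r^s$ equals $f_r$ on the endpoints of narrow intervals, and hence everywhere outside the narrow intervals. The recursion and continuity give
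$$H^s_{o(L)}=H^s_{t(L)}\quad\text{on }S(L).$$
Using backward paths, construct $H_r^u:U_r\to U_r'$ in the same way. By (B3), $H_r=H_r^s\times H_r^u$ is a homeomorphism $\Omega_r\to\Omega'_r$. Moreover $H_{o(L)}=H_{t(L)}$ on $L$.

**Step 3: gluing.** By Proposition 4, the maps $H_r$ agree on overlaps outside $\Delta$. By continuity they agree on the whole overlaps. The same holds for their inverses. They therefore define a homeomorphism
$$H:\bigcup_r\Omega_r\longrightarrow\bigcup_r\Omega'_r.$$

The complement of each union is closed, discrete and $G$-invariant. By (O1) it is empty or infinite. If one complement is empty, so is the other, since a punctured plane is not a plane. Otherwise the missing points are exactly the isolated ends of the two unions. In both cases $H$ extends to a homeomorphism of planes. The extension preserves the foliations by continuity.

**Step 4: uniqueness.** Suppose a homeomorphism of $\mathcal O$ preserves each foliation and each $L\in\mathcal L$. Its action on $S(L)$ preserves the intervals of every level, so it is trivial by Step 1. The same holds on $U(L)$. The lozenges have dense union in $\mathcal O$, so the homeomorphism is the identity. ∎

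*Proof of Theorem A.* An orbit equivalence homotopic to the identity lifts equivariantly, so it induces an isomorphism of blueprints of the stated kind.

Conversely, let $M$ be any graph manifold, and apply Proposition 6 in its simple cover. The group $\pi_1M$ permutes the lozenges, since they are canonical. If $L\mapsto L'$ is $\pi_1M$-equivariant, then for each $\gamma\in\pi_1M$ the map $\gamma^{-1}H\gamma$ induces the same bijection as $H$. By uniqueness, $H$ is equivariant. Now (O3) gives an orbit equivalence homotopic to the identity. When $M$ is simple, it is isotopic to the identity by [Wa]. ∎

**Corollary 7.** *The group $Z$ of homeomorphisms of $\mathcal O$ that preserve each foliation and commute with $G$ is finitely generated abelian.*

*Proof.* By (O4), $Z$ preserves each chain $C_e$. It acts there by translations, since it commutes with $G_e$. Taking one edge from each $G$-orbit gives a homomorphism $Z\to\mathbb Z^N$. Its kernel fixes every lozenge, so it is trivial by Proposition 6. ∎

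## 5. Bounding the blueprint

**Lemma 8.** *If $e$ joins two free vertices, every corner of $C_e$ is a turn. If $u$ is periodic, every vertex of valence two in $Y_u$ is a turn in the chain of a free neighbour of $u$.*

*Proof.* In either case, let $K,L$ be the two lozenges at the corner $a$ in question. They belong to the same two chambers and are consecutive in a chain of each.

Suppose $o(K)=o(L)$, so that also $t(K)=t(L)$. By (B4), $K$ and $L$ share both a stable and an unstable side at $a$. Then $a$ has only two quadrants, so it is a one-prong orbit. This is excluded.

Hence each of the two chains passes between an exit and an entrance at $a$. This happens only at a turn of a geodesic block. ∎

**Lemma 9.** *If $e=vw$ joins two free vertices, then $\tau_{v,e}=s_e\tau_{w,e}$ for some sign $s_e$, and $k_vk_w>0$.*

*Proof.* By Lemma 8, all runs in $C_e$ have length one. So $a\in G_e$ shifts $C_e$ by $2|\tau_{v,e}(a)|=2|\tau_{w,e}(a)|$ places. This gives the first claim.

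Orient $\mathcal O$ so that the flow direction followed by the orientation of $\mathcal O$ is the orientation of $\widetilde M$. For $L\in C_e$, orient $S(L)$ and $U(L)$ in the directions in which a nontrivial element of $G_e$ fixing $L$ moves them. The product orientation does not depend on the element. Let $\operatorname{sgn}L=\pm1$ according to whether it agrees with the orientation of $\mathcal O$.

This definition is symmetric in $v$ and $w$. It therefore suffices to prove that $\operatorname{sgn}L=\operatorname{sign}k_v$ for every $L\in C_e$.

Let $\varepsilon=\pm1$ compare the product orientation of $S_v\times U_v$ with that of $\mathcal O$. Let $g=n\partial_{v,e}+mh_v$, with $n>0$, generate $\ker\tau_{v,e}$. It moves the points of $\mathbb R\setminus\Pi_e$ upwards. Each fibre over $\Pi_e$ contains one narrow interval, whose endpoints are attracting or repelling, so $g$ moves that interval downwards. Thus $g$ moves one factor of each $L\in C_e$ up and the other down, and
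$$\operatorname{sgn}L=-\varepsilon.$$

Now take an exit $L$. In suitable increasing coordinates on $L$, the element $g$ translates by $(-1,1)$. The chain runs through $L$ in the direction $(1,1)$, and $(\operatorname{sign}k_v)h_v$ shifts the chain in that direction. The pair $(1,1),(-1,1)$ is positive for the product orientation.

On an exit band the flow points outwards, so the boundary orientation is that of $\mathcal O$. Hence
$$\varepsilon=\operatorname{sign}\omega_{v,e}\big((\operatorname{sign}k_v)h_v,\ g\big)=-\operatorname{sign}k_v.$$
So $\operatorname{sgn}L=\operatorname{sign}k_v$, as required. ∎

**Proposition 10.** *The integers $|k_v|$, and the numbers $\ell_e$ of lozenges in $C_e/G_e$, are bounded in terms of $M$ alone.*

*Proof.* There are finitely many choices for the set of free pieces and for the signs $s_e$. Fix them. Let $\Lambda$ be a component of the subgraph of the JSJ graph $T/G$ spanned by the free pieces.

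For a JSJ edge $e=vw$, write in $G_e\otimes\mathbb Q$
$$\partial_{v,e}=a_{v,e}h_v+b_eh_w,\qquad b_e=\frac1{\omega_{v,e}(h_w,h_v)}.$$
Since $\omega_{w,e}=-\omega_{v,e}$, the number $b_e$ is the same from both ends of $e$.

Let $v\in\Lambda$. If $w$ is periodic, then $h_w$ fixes the lozenges of $C_e$, so $\tau_{v,e}(h_w)=0$. If $w$ is free, then $\tau_{v,e}(h_w)=s_ek_w$. Equation (1) becomes
$$\Big(\sum_{e\ni v}a_{v,e}\Big)k_v+\sum_{e=vw\subset\Lambda}s_eb_e\,k_w=\chi(\Sigma_v)\qquad(v\in\Lambda).$$
This is a system $Ak=\chi$, where $A$ is a **symmetric** matrix determined by $M$ and our choices.

The matrix may be singular. However, if $k^0$ is one solution, then every solution $k$ satisfies
$$\chi\cdot k=(Ak^0)\cdot k=k^0\cdot(Ak)=k^0\cdot\chi.$$
All $\chi(\Sigma_v)$ are negative. By Lemma 9, the $k_v$ coming from a flow have a common sign on $\Lambda$. Therefore
$$\sum_{v\in\Lambda}|\chi(\Sigma_v)|\,|k_v|=|k^0\cdot\chi|,$$
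which bounds each $|k_v|$.

For an edge $e$ at a free vertex $v$, the number of turns in $C_e/G_e$ is
$$2[\mathbb Z:\tau_{v,e}(G_e)]\le2|k_v|.$$
By Lemma 8, this bounds $\ell_e$ when both ends of $e$ are free. It also bounds the number of vertices of valence two in each spine $Y_u/F_u$.

That spine has at most $2|\chi(\Sigma_u)|$ vertices of higher valence, and its Euler characteristic is fixed. So it has boundedly many edges. Every remaining $\ell_e$ is the length of a boundary cycle of such a spine. ∎

## 6. Finiteness on simple manifolds

Let $\mathcal P$ be a set of pieces. Let $\mathcal F_{\mathcal P}$ be the set of isotopic equivalence classes of flows whose periodic pieces are exactly those in $\mathcal P$. By (O3), we may view its elements as conjugacy classes of $G$-actions on orbit spaces.

An automorphism of $G$ that restricts to a conjugation on every edge group preserves the conjugacy class of each $G_v$. It induces an outer automorphism of $F_v=G_v/\langle h_v\rangle$. Let $E_{\mathcal P}\le\mathrm{Out}(G)$ consist of the classes of such automorphisms that induce the trivial outer automorphism of $F_v$ for all $v\notin\mathcal P$. This group contains:

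- **(a)** the Dehn twists along JSJ tori;
- **(b)** the vertical twists supported in one piece, given on $G_v$ by $g\mapsto gh_v^{\lambda(g)}$, where $\lambda:G_v\to\mathbb Z$ vanishes on all edge groups at $v$;
- **(c)** the maps $f\times\mathrm{id}$ on a piece in $\mathcal P$, where $f$ fixes $\partial\Sigma_v$ pointwise.

**Proposition 11.** *The group $E_{\mathcal P}$ acts on $\mathcal F_{\mathcal P}$ with finitely many orbits and with polycyclic-by-finite stabilisers.*

*Proof.* **Local models.** A map of type (b) or (c) changes the isomorphism class of the local model only in its own piece. We show that these maps reduce the local models to a finite list.

At a periodic vertex, the spine has boundedly many edges by Proposition 10. There are finitely many such spines up to isotopy and homeomorphisms of $\Sigma_v$ fixing the boundary.

At a scalloped vertex, the kernels of $\sigma^s,\sigma^u$ are generated by the two adjacent fibres, and the images have bounded index. So there are finitely many blocks, by Lemma 1.

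At a free vertex $v$, each $\tau_{v,e}$ has finitely many possibilities, since its values on the two adjacent fibres are bounded. Two lifts $\rho$ with the same $\tau_{v,e}$ for all $e$ differ by a homomorphism $G_v\to\mathbb Z$ vanishing on the edge groups. A twist of type (b) changes $\rho$ by $k_v\lambda$. Since $k_v\ne0$, there are finitely many lifts modulo these twists. For each lift, $\Pi/G_v$ is finite and the run lengths $m^s,m^u$ are bounded by the $\ell_e$. Lemma 1 again gives finitely many blocks.

**Gluings.** Suppose two flows have isomorphic local models, and choose an equivariant family of isomorphisms $f_v$. For $e=vw$, the map $f_w^{-1}f_v$ on $C_e$ commutes with $G_e$. It is therefore a shift by some integer $d_e$.

The Dehn twist by $b\in G_e$ along the corresponding torus leaves the local models unchanged and composes the gluing with $b^{\pm1}$. The group $G_e$ realises all shifts in $\ell_e\mathbb Z$. So if every $d_e$ is divisible by $\ell_e$, the blueprints become isomorphic after twists of type (a). The twisted flows are then isotopically equivalent, by Theorem A.

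Each list of local models thus accounts for at most $\prod_{e\in T'/G}\ell_e$ orbits. Hence there are finitely many orbits.

**Stabilisers.** An element stabilising a flow preserves the isomorphism class of each $F_v$-tree $Y_v$ with $v\in\mathcal P$. Its image in $\mathrm{Out}(F_v)$ is then induced by an automorphism of the finite graph $Y_v/F_v$. So a finite-index subgroup of the stabiliser lies in $E_\emptyset$. It remains to show that $E_\emptyset$ is polycyclic.

Up to conjugation, an element of $E_\emptyset$ acts on $G_v$ by $g\mapsto gh_v^{\lambda_v(g)}$, with $\lambda_v\in\mathrm{Hom}(F_v,\mathbb Z)$. This defines a homomorphism
$$E_\emptyset\to\prod_{v\in T/G}\mathrm{Hom}(F_v,\mathbb Z).$$
An element of its kernel acts on each $G_v$ as conjugation by some $a_v$. For $e=vw$, the element $a_v^{-1}a_w$ centralises $G_e$, so it lies in $G_e$. The kernel therefore consists of products of Dehn twists along JSJ tori, and these form a finitely generated abelian group. So $E_\emptyset$ is polycyclic. ∎

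## 7. Proof of Theorem B

Let $M$ be any graph manifold and $\Gamma=\pi_1M$. Let $G\lhd\Gamma$ correspond to a finite regular simple cover, and set $Q=\Gamma/G$.

The centraliser of $G$ in $\Gamma$ meets $G$ trivially, so it is finite. Since $M$ is aspherical, $\Gamma$ is torsion-free and this centraliser is trivial. Thus $Q$ embeds in $\mathrm{Out}(G)$, and $\Gamma$ is the preimage of $Q$ in $\mathrm{Aut}(G)$. In particular:

**(∗)** Every automorphism of $G$ whose outer class normalises $Q$ extends to an automorphism of $\Gamma$.

A flow on $M$ lifts to a $Q$-fixed point of $\mathcal F_{\mathcal P}$ for some $Q$-invariant set $\mathcal P$. There are finitely many such sets, so fix one. The group $Q$ normalises $E_{\mathcal P}$. By Proposition 11, the group $E=E_{\mathcal P}Q$ acts on $\mathcal F_{\mathcal P}$ with finitely many orbits and polycyclic-by-finite stabilisers.

**Step 1: the $Q$-fixed points form finitely many orbits of the normaliser $N_E(Q)$.**

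It suffices to consider one orbit $E\psi$. If $a\psi$ is fixed by $Q$, then $a^{-1}Qa$ is a finite subgroup of $\mathrm{Stab}(\psi)$. A polycyclic-by-finite group has finitely many conjugacy classes of finite subgroups [Se, Chapter 8].

Suppose that $a\psi$ and $b\psi$ give conjugate subgroups, say
$$a^{-1}Qa=s^{-1}b^{-1}Qbs\quad\text{with } s\in\mathrm{Stab}(\psi).$$
Then $bsa^{-1}$ normalises $Q$ and sends $a\psi$ to $b\psi$. This proves Step 1.

By (∗), we can therefore precompose the orbit space action of each flow on $M$ with an automorphism of $\Gamma$, so that the restrictions to $G$ fall into finitely many conjugacy classes.

**Step 2: each of these $G$-actions has finitely many extensions to $\Gamma$, up to conjugacy.**

Let $\theta,\theta'$ be actions of $\Gamma$ on $\mathcal O$ that preserve each foliation and extend the given action of $G$. Then
$$z(\gamma)=\theta'(\gamma)\theta(\gamma)^{-1}$$
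commutes with $G$, so it lies in the group $Z$ of Corollary 7. It depends only on the class of $\gamma$ in $Q$. It is a 1-cocycle for the action of $Q$ on $Z$ by conjugation through $\theta$.

Cohomologous cocycles give actions that are conjugate by an element of $Z$. Since $Q$ is finite and $Z$ is finitely generated abelian, $H^1(Q;Z)$ is finite. This proves Step 2.

The orbit space actions of pseudo-Anosov flows on $M$ thus fall into finitely many classes, up to conjugacy and automorphisms of $\Gamma$. By (O3), $M$ carries finitely many pseudo-Anosov flows up to orbit equivalence. ∎
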